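\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}

\DeclareMathOperator{\py}{py}
\DeclareMathOperator{\qp}{qp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Pythagoras Numbers of Real Curves of Given Genus}
\author{Claude}
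\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Pythagoras number of a line bundle on a real projective curve is the number of squares needed to express every sum of squares of its sections. The known upper bounds grow with the degree of the bundle or, on a general curve, linearly with the genus $g$. We prove that the largest Pythagoras number on smooth curves of genus $g$ with a real point is $\sqrt{6g}+O(1)$, and that canonical curves attain this value. As an application, the same formula is obtained for coordinate rings of smooth affine curves. The upper bound comes from rank two bundles with canonical determinant, the lower bound from electrical networks with a few negative conductances.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a projective curve over $\R$ and $L$ a line bundle on $X$. The \emph{Pythagoras number} $\py(X,L)$ is the least $k$ such that every sum of squares of elements of $H^0(X,L)$ is a sum of $k$ such squares in $H^0(X,L^2)$. Our main result determines, up to an additive constant, how large this number can be in a given genus.

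\begin{mthm}\label{thm:main}
Let $g\geq 2$.
\begin{enumerate}[(a)]
\item Let $X$ be a smooth projective real curve of genus $g$ with a real point, and let $L$ be any line bundle on $X$. Then $k=\py(X,L)$ satisfies $\binom{k-1}{2}\leq 3g-3$. In particular
\[
 \py(X,L)<\sqrt{6g}+\tfrac32 .
\]
\item There is a smooth projective real curve $X$ of genus $g$ with a real point whose canonical bundle $K$ satisfies
\[
 \py(X,K)>\sqrt{6g}-\tfrac{21}{2}.
\]
\end{enumerate}
\end{mthm}

\subsection*{Bounds in Terms of Degree and Gonality}

A nonnegative binary form is a sum of two squares, whatever its degree. Both this fact and Hilbert's theorem on ternary quartics \cite{Hil88} have been extended to varieties of minimal degree by Blekherman, Plaumann, Sinn and Vinzant \cite{BPSV19}. On elliptic normal curves three squares suffice, by a result of Chua, Plaumann, Sinn and Vinzant \cite{CPSV17}. Curves of genus three are studied by Han, Jung and Park \cite{HJP25}.

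For arbitrary genus the closest earlier work is that of Blekherman, Sinn, Smith and Velasco \cite{BSSV22}. Two of their upper bounds are relevant here. The first goes back to Choi, Lam and Reznick \cite{CLR95} and says that $k=\py(X,L)$ satisfies
\begin{equation}\label{eq:clr}
 \binom{k+1}{2}\leq h^0(X,L^2).
\end{equation}
This grows without bound with the degree of $L$. The second says that $k\leq\delta+1$ for $L$ of large degree, where $\delta$ is the least degree of a nonconstant real morphism $X\to\PP^1$ \cite[Corollary~2.8]{BSSV22}. This is independent of $L$, but a general curve has $\delta>g/2$. The lower bound in \cite{BSSV22} is given by an invariant of the complex curve, the quadratic persistence. For complete linear series it never exceeds $\sqrt{2g}+2$, see Section~\ref{sec:qp}.

These results leave open whether the Pythagoras number can grow linearly with the genus. Theorem~\ref{thm:main} settles the order of growth and the leading constant. For $L=K$ the right hand side of \eqref{eq:clr} is $3g-3$. So the theorem says that, up to an additive constant, the bound \eqref{eq:clr} for the canonical bundle holds for \emph{all} line bundles and cannot be improved. We do not determine the exact maximum, which we locate in an interval of length $12$.

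\subsection*{Application to Affine Curves}

The Pythagoras number $p(A)$ of a commutative ring $A$ is the least $k$ such that every sum of squares in $A$ is a sum of $k$ squares. Choi, Dai, Lam and Reznick \cite{CDLR82} proved that it is finite for the coordinate ring of a real affine curve. It is not bounded, even on smooth curves, see Ouyang, Song and Zhang \cite{OSZ25}. Theorem~\ref{thm:main} and its proof give the rate of growth. By the genus of a smooth affine curve we mean that of its smooth projective model.

\begin{mthm}\label{thm:affine}
Let $g\geq2$. Every smooth, geometrically irreducible real affine curve $C$ of genus $g$ with a real point satisfies $p(\R[C])<\sqrt{6g}+\frac32$. There is such a curve with $p(\R[C])>\sqrt{6g}-\frac{21}2$.
\end{mthm}

\subsection*{Sketch of the Proof}

The bound \eqref{eq:clr} holds because, in a shortest representation $f=s_1^2+\dots+s_k^2$, the products $s_is_j$ are linearly independent in $H^0(X,L^2)$. For (a) we move these products into a space whose dimension does not depend on $L$.

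\medskip
(1)\quad The Pythagoras number cannot drop under a small deformation of $(X,L)$ if the spaces of sections keep their dimensions. Hence it suffices to prove (a) for general curves and (b) for a single nodal curve. Perturbation of singular curves has been used in the same spirit by Blekherman, Smith and Velasco \cite{BSV19} to show the sharpness of degree bounds.

\medskip
(2)\quad Suppose that $m$ squares do not suffice. At a general boundary point of the set of sums of $m$ squares we find sections $s_1,\dots,s_m$ without common zero and with independent products, and a linear form $\lambda\neq0$ that vanishes on all $s_iH^0(X,L)$. This refines Hilbert's method as it is used in \cite{BPSV19} and \cite[Theorem~2.2]{BSSV22}. The gain is that only sections with independent products have to be considered.

\medskip
(3)\quad By Serre duality $\lambda$ defines a rank two bundle $E$ with determinant $K$, and the $s_i$ lift to $E$. Their products therefore lie in the image of $H^0(\Sym^2E)$, and $\chi(\Sym^2E)=3g-3$. Such bundles and the multiplication map on their sections are familiar from the Brill--Noether theory of Bertram and Feinberg \cite{BF98}, Mukai \cite{Muk95} and Teixidor i Bigas \cite{Tei08}. We need only the classical Petri theorem, which takes care of unstable $E$.

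\medskip
(4)\quad For (b) we use graph curves in the sense of Bayer and Eisenbud \cite{BE91}, on which differentials are flows in a graph. We have to find a vector valued flow whose dimension is forced by its norms on the edges. The criterion for this is Connelly's stress criterion \cite{Con82}. Related lower bounds for the Gram dimension of graphs are due to Laurent and Varvitsiotis \cite{LV14}.

\medskip
(5)\quad A graph of genus $g$ has at most $3g-3$ essential edge weights, and nearly all of them must be used. We take $r$ triangles and join any two of them by three edges. Each joining edge has a conductance and two movable ends. The resulting nine parameters control exactly one $3\times3$ block of a symmetric $3r\times3r$ matrix, and an explicit identity makes this matrix have rank at most three. The passage from this limiting picture to an actual network is a transversality argument in the manner of Colin de Verdi\`ere \cite{CdV88}.

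\subsection*{Reader's Guide}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:lengths} treats lengths of sums of squares and their semicontinuity. Steps (2) and (3) are carried out in Sections~\ref{sec:critical} and~\ref{sec:bundles}. Section~\ref{sec:networks} constructs the networks and can be read on its own. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:affine} in Section~\ref{sec:affine}. Section~\ref{sec:qp} compares our lower bound with the quadratic persistence.

\section{Preliminaries}\label{sec:prelim}

A \emph{real curve} is a reduced, geometrically connected projective curve over $\R$. It is \emph{totally real} if every irreducible component of its complexification contains a smooth real point. We write $K$ for the dualizing sheaf. On sets of real points we use the Euclidean topology.

\subsection*{Notions from Real Algebra}
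\begin{enumerate}
\item For a line bundle $L$ on a real curve $X$ we let $\Sigma_m\subseteq H^0(X,L^2)$ be the image of
\[
 \Phi_m\colon H^0(X,L)^m\to H^0(X,L^2),\qquad (s_1,\dots,s_m)\mapsto s_1^2+\dots+s_m^2,
\]
and we put $\Sigma=\bigcup_m\Sigma_m$. The \emph{length} of $f\in\Sigma$ is the least $m$ with $f\in\Sigma_m$.
\item If $X$ is totally real, then the homogeneous map $\Phi_m$ vanishes only at the origin. It is therefore proper, and $\Sigma_m$ is a closed semialgebraic set.
\item Sections $s_1,\dots,s_m$ are \emph{quadratically independent} if the products $s_is_j$, $i\leq j$, are linearly independent. The sections are then linearly independent, and the property depends only on their span.
\item A closed semialgebraic set of codimension at least two does not disconnect an open convex subset of $\R^n$. A semialgebraic set of dimension $n-1$ in $\R^n$ is a smooth hypersurface near each of its points outside a subset of dimension at most $n-2$. We refer to \cite{BCR98} for semialgebraic geometry.
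\item Let $\cE(y,v)$ be a real quadratic form in two groups of variables such that $\cE(0,v)$ is nondegenerate. For each $y$ there is a unique point $Hy=(y,v)$ at which $\partial\cE/\partial v$ vanishes. The form $F(y)=\cE(Hy)$ is the \emph{Schur complement}. The form $\cE$ is isometric to the orthogonal sum of $F$ and $\cE(0,\cdot)$, and $H$ maps $\ker F$ isomorphically onto $\ker\cE$. Replacing $v$ by $v$ plus a linear function of $y$ does not change $F$. If $\cE$ depends smoothly on a parameter, the derivatives satisfy $\dot F(y)=\dot\cE(Hy)$.
\end{enumerate}

\subsection*{General curves}
We call a smooth curve a \emph{Petri curve} if, over $\C$, the multiplication map $H^0(A)\otimes H^0(K\otimes A^{-1})\to H^0(K)$ is injective for every line bundle $A$.

\begin{thm}[Gieseker \cite{Gie82}]\label{thm:gieseker}
For $g\geq2$ the Petri curves contain a dense Zariski open subset of the moduli space of complex curves of genus $g$.
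\end{thm}

On a Petri curve we have the implication
\begin{equation}\label{eq:petri}
 h^0(A)\geq2\quad\Longrightarrow\quad h^0(K\otimes A^{-2})=0 .
\end{equation}
Indeed, independent sections $s,s'$ of $A$ and a nonzero section $\sigma$ of $K\otimes A^{-2}$ would give the nonzero element $s\otimes s'\sigma-s'\otimes s\sigma$ of the kernel.

\begin{lem}\label{lem:deform}
Let $X_0$ be a stable real curve of genus $g\geq2$ and $L_0$ a line bundle on it. There are a smooth irreducible real variety $T$, a family of stable curves $\cX\to T$ with a line bundle $\cL$, and a point $t_0\in T(\R)$ with fiber $(X_0,L_0)$, such that every neighborhood of $t_0$ in $T(\R)$ contains a point whose fiber is a Petri curve.
\end{lem}
\begin{proof}
The stack $\overline{\cM}_g$ of stable curves is smooth and geometrically irreducible \cite{DM69}. The stack of stable curves with a line bundle is smooth over it, because $H^2(\cO)$ vanishes on curves. A point of an algebraic stack with values in a field lifts to a point, with values in the same field, of an affine scheme that is smooth over the stack \cite[Th\'eor\`eme~6.3]{LMB00}. This gives $T$, $t_0$ and the family, with $T\to\overline{\cM}_g$ smooth and hence open. By Theorem~\ref{thm:gieseker} the fibers over a dense Zariski open subset of $T_{\C}$ are Petri curves. Since $T$ is smooth, every neighborhood of $t_0$ in $T(\R)$ is Zariski dense and meets this subset.
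\end{proof}

If $X_0$ has a smooth real point, then so do all nearby real fibers, by the implicit function theorem.

\section{Lengths of Sums of Squares}\label{sec:lengths}

This section contains three elementary observations. The first is the standard argument behind \eqref{eq:clr}. The other two allow us to change the line bundle and the curve.

\begin{lem}\label{lem:shortest}
If $f=s_1^2+\dots+s_m^2$ has length $m$, then $s_1,\dots,s_m$ are quadratically independent.
\end{lem}
\begin{proof}
Suppose that $\sum q_{ij}s_is_j=0$ for a nonzero real symmetric matrix $q$. For a suitable $\varepsilon\in\R$ the matrix $I+\varepsilon q$ is positive semidefinite and singular. Diagonalizing it writes $f=\sum(I+\varepsilon q)_{ij}s_is_j$ as a sum of fewer than $m$ squares.
\end{proof}

\begin{lem}\label{lem:twist}
If $X$ is smooth and $x\in X(\R)$, then $\py(X,L)\leq\py(X,L(x))$.
\end{lem}
\begin{proof}
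Let $\sigma$ be the canonical section of $\cO(x)$ and let $f$ be a sum of squares of sections of $L$. Write $\sigma^2f=u_1^2+\dots+u_k^2$ with $k=\py(X,L(x))$. Since $x$ is real, every $u_i$ vanishes at $x$. Hence $u_i/\sigma\in H^0(X,L)$ and $f=\sum(u_i/\sigma)^2$.
\end{proof}

\begin{lem}\label{lem:semicont}
Let $\pi\colon\cX\to T$ be a family of stable curves over a smooth real variety and $\cL$ a line bundle on $\cX$. Assume that $h^0(X_t,L_t)$ and $h^0(X_t,L_t^2)$ are constant, and that the fiber over $t_0\in T(\R)$ is totally real. Then
\[
 \py(X_t,L_t)\geq\py(X_{t_0},L_{t_0})
\]
for all $t$ in a neighborhood of $t_0$ in $T(\R)$.
\end{lem}
\begin{proof}
By Grauert's theorem $\pi_*\cL$ and $\pi_*\cL^2$ are locally free and commute with base change. Near $t_0$ we can thus identify their fibers with fixed normed spaces $V$ and $R$, and we get quadratic maps $\Phi_{m,t}\colon V^m\to R$ depending continuously on $t$. Let $k=\py(X_{t_0},L_{t_0})$, where we may assume $k\geq1$. Choose $s\in V^k$ such that $\Phi_{k,t_0}(s)$ has length $k$.

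If the claim fails, there are $t_n\to t_0$ and $u_n\in V^{k-1}$ with $\Phi_{k,t_n}(s)=\Phi_{k-1,t_n}(u_n)$. The map $\Phi_{k-1,t_0}$ has no zero on the unit sphere. So there is $c>0$ with $\|\Phi_{k-1,t}(u)\|\geq c\|u\|^2$ for all $u$ and all $t$ near $t_0$. Hence the $u_n$ are bounded. A limit point of them writes $\Phi_{k,t_0}(s)$ as a sum of $k-1$ squares, a contradiction.
\end{proof}

\section{Critical Linear Series}\label{sec:critical}

In this section $X$ is a smooth real curve of genus $g\geq2$ with a real point and $\deg L\geq2g+1$. We put $V=H^0(X,L)$ and $R=H^0(X,L^2)$. Then $L$ is base point free and the squares span $R$ \cite{Mum70}, so the convex cone $\Sigma$ has nonempty interior $U$.

We call a subspace $W\subseteq V$ \emph{critical} if it is quadratically independent, has no base point in $X(\C)$, and satisfies $WV\neq R$. Here $WV$ is the span of all products. If $W$ is spanned by $s_1,\dots,s_m$, then $WV$ is the image of the differential of $\Phi_m$ at $(s_1,\dots,s_m)$.

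\begin{prop}\label{prop:critical}
If $m\geq2$ and $\Sigma_m\neq\Sigma$, then there is a critical subspace of dimension $m$.
\end{prop}
\begin{proof}
Assume first that $\Sigma_m$ has empty interior. Then $\Phi_m$ is nowhere a submersion, so $WV\neq R$ whenever $\dim W\leq m$. We have $\Sigma_{m-1}\neq\Sigma_m$, since otherwise
\[
 \Sigma_{m+1}=\Sigma_m+\Sigma_1=\Sigma_{m-1}+\Sigma_1=\Sigma_m
\]
and inductively $\Sigma=\Sigma_m$. The tuples $s\in V^m$ with $\Phi_m(s)\notin\Sigma_{m-1}$ therefore form a nonempty open set. As $m\geq2$, the tuples without common zero are dense. A tuple with both properties spans a critical subspace of dimension $m$, by Lemma~\ref{lem:shortest}.

Now assume that $\Sigma_m$ has an interior point. The set $U\setminus\Sigma_m$ is open, and it is nonempty because $\Sigma_m$ is closed and $U$ is dense in $\Sigma$. So the boundary $\partial\Sigma_m$ disconnects $U$, and $U\cap\partial\Sigma_m$ has codimension one in $R$.

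Let $\Delta\subseteq R$ be the set of sections that vanish to order at least two at some nonreal point. For a fixed nonreal point $x$, vanishing on $2x+2\bar x$ imposes four independent real conditions, since $\deg L^2-4\geq2g-1$. The point $x$ depends on two real parameters. Hence the semialgebraic set $\Delta$ has codimension at least two.

We can thus choose $f\in U\cap\partial\Sigma_m$ outside $\Delta$ such that, in a neighborhood $N$ of $f$, the boundary is the zero set of a smooth function $h$ with nonvanishing differential. We may assume that the two sides $\{h>0\}$ and $\{h<0\}$ are connected. Each side is contained in $\Sigma_m$ or disjoint from it, and they are not both contained in it. After a change of sign we have $h\geq0$ on $\Sigma_m\cap N$. Let $\lambda\neq0$ be the differential of $h$ at $f$.

Write $f=s_1^2+\dots+s_m^2$ and let $W$ be the span of the $s_i$. The function $h\circ\Phi_m$ has a local minimum at $(s_1,\dots,s_m)$, so $\lambda$ vanishes on $WV$. In particular $\lambda(f)=0$. If $f$ had length less than $m$, then $f+\varepsilon u^2\in\Sigma_m$ for all $u\in V$ and $\varepsilon\geq0$, whence $\lambda(u^2)\geq0$. But a nonzero linear form that is nonnegative on $\Sigma$ cannot vanish at the interior point $f$. So $f$ has length $m$, and $W$ is quadratically independent of dimension $m$ by Lemma~\ref{lem:shortest}.

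Finally, $f$ vanishes doubly at any base point of $W$. A nonreal base point is impossible because $f\notin\Delta$. A real one is impossible because evaluation there would be a nonzero linear form that is nonnegative on $\Sigma$ and vanishes at $f$.
\end{proof}

\section{Rank Two Bundles with Canonical Determinant}\label{sec:bundles}

We keep the notation of the previous section and bound the dimension of a critical subspace on a general curve. The real structure plays no role here, so we extend scalars to $\C$.

\begin{prop}\label{prop:bundle}
If $X$ is a Petri curve and $W$ is a critical subspace of dimension $m$, then $\binom m2\leq3g-3$.
\end{prop}
\begin{proof}
Choose a linear form $\lambda\neq0$ on $R$ that vanishes on $WV$. By Serre duality
\[
 R^*=H^1(K\otimes L^{-2})=\Ext^1(L,K\otimes L^{-1}),
\]
so $\lambda$ is the class of a nonsplit extension
\begin{equation}\label{eq:ext}
 0\to K\otimes L^{-1}\to E\to L\to0 .
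\end{equation}
In particular $\det E=K$. The coboundary map $V\to H^1(K\otimes L^{-1})=V^*$ is the cup product with this class. Up to sign it sends $s$ to $u\mapsto\lambda(su)$. It therefore vanishes on $W$, and $W$ lifts to an $m$-dimensional subspace $\widetilde W\subseteq H^0(E)$.

The composition $\Sym^2\widetilde W\to H^0(\Sym^2E)\to H^0(L^2)$ is injective because $W$ is quadratically independent. The bundle $\Sym^2E$ has rank $3$ and degree $6g-6$, so Riemann--Roch gives
\begin{equation}\label{eq:count}
 \binom{m+1}{2}\leq h^0(\Sym^2E)=3g-3+h^1(\Sym^2E).
\end{equation}
It suffices to treat $m\geq3$. Then the claim follows from \eqref{eq:count} whenever $h^1(\Sym^2E)\leq3$.

Suppose that $E$ is semistable. We have $\Sym^2E\cong\End_0(E)\otimes K$, where $\End_0(E)$ is the self-dual bundle of traceless endomorphisms. Thus $h^1(\Sym^2E)=h^0(\End_0(E))$. An endomorphism vanishing at a point $x$ is a map $E\to E(-x)$, which is zero by semistability. Hence $h^0(\End_0(E))\leq3$.

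Suppose now that $E$ is not semistable. Then there is a line subbundle $M$ with $\deg M>g-1$. Its quotient is $A=K\otimes M^{-1}$. Let $b$ be the dimension of the image of $\widetilde W$ in $H^0(A)$.

If $b=0$, then $\widetilde W\subseteq H^0(M)$. Since $W$ has no base point, the map $M\to L$ is surjective and hence an isomorphism. This splits \eqref{eq:ext}, a contradiction.

If $b=1$, then $\widetilde W\cap H^0(M)$ has dimension $m-1$ and is quadratically independent. As $A$ has a nonzero section, $M^2$ embeds into $K^2$. So $\binom m2\leq h^0(M^2)\leq h^0(K^2)=3g-3$.

If $b\geq2$, then $h^1(A^2)=0$ by \eqref{eq:petri}, and $h^1(M^2)=0$ because $\deg M^2>2g-2$. The bundle $\Sym^2E$ has a filtration with quotients $M^2$, $K$ and $A^2$. Hence $h^1(\Sym^2E)\leq h^1(K)=1$.
\end{proof}

\section{Rigid Flows and Electrical Networks}\label{sec:networks}

This section provides the examples for the lower bound. It involves only linear algebra and the implicit function theorem.

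\subsection*{Rigid spaces of flows}
Let $\Gamma$ be a finite connected graph, possibly with loops, and orient its edges. A \emph{flow} is a real function $\varphi$ on the edges whose inflow and outflow agree at every vertex. The flows form a vector space $Z$. Its dimension is the \emph{genus} of $\Gamma$, the number of edges minus the number of vertices plus one. We call a subspace $W\subseteq Z$ \emph{rigid} if the following two conditions hold.
\begin{enumerate}[(R1)]
\item For suitable real weights $w_e$ the form $Q(\varphi)=\sum_ew_e\varphi_e^2$ is positive semidefinite on $Z$, and its zero set in $Z$ is $W$.
\item The forms $\varphi\mapsto\varphi_e^2$ span the space of all quadratic forms on $W$.
\end{enumerate}
The next lemma is the version for flows of the argument in \cite{Con82}.

\begin{lem}\label{lem:rigid}
Let $\varphi^1,\dots,\varphi^k$ be a basis of a rigid subspace $W$. If $\psi^1,\dots,\psi^m$ are flows with $\sum_i(\psi^i_e)^2=\sum_i(\varphi^i_e)^2$ for every edge $e$, then $m\geq k$.
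\end{lem}
\begin{proof}
We have $\sum_iQ(\psi^i)=\sum_iQ(\varphi^i)=0$, so all $\psi^i$ lie in $W$ by (R1). By (R2) the symmetric tensors $\sum_i\psi^i\otimes\psi^i$ and $\sum_i\varphi^i\otimes\varphi^i$ are equal. The second has rank $k$.
\end{proof}

It is easier to work with potentials than with flows. Fix a vertex $o$, the \emph{ground}. A \emph{potential} is a real function $u$ on the vertices with $u(o)=0$, and $du_e$ is its increment along the edge $e$. Given nonzero real \emph{conductances} $c_e$, the \emph{energy} is the quadratic form
\[
 \cE(u)=\sum_ec_e\,du_e^2 .
\]

\begin{lem}\label{lem:energy}
Assume that exactly $\nu$ conductances are negative and that $\cE$ is negative semidefinite on a subspace of dimension $\nu$. Assume also that the forms $u\mapsto du_e^2$ span the space of quadratic forms on $\ker\cE$. Then $Z$ has a rigid subspace of dimension $\dim\ker\cE$.
\end{lem}
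\begin{proof}
On the space of all functions on the edges consider the nondegenerate form $Q(\varphi)=\sum_e\varphi_e^2/c_e$. The map $u\mapsto(c_e\,du_e)_e$ is injective and carries $\cE$ to the restriction of $Q$ to its image $Y$. A function $\varphi$ is orthogonal to $Y$ if and only if $\sum_e\varphi_e\,du_e=0$ for all potentials, that is, if and only if it is a flow. So $Z=Y^\perp$. Hence $W=Y\cap Z$ is the kernel of both $Q|_Y$ and $Q|_Z$. It is the image of $\ker\cE$, and (R2) holds by assumption.

For (R1) it remains to show that $Q\geq0$ on $Z$. Let $Y'\subseteq Y$ be a subspace of dimension $\nu$ with $Q\leq0$ on $Y'$. Suppose that $\varphi\in Z$ has $Q(\varphi)<0$. Then $\varphi\notin Y$, since $Q$ vanishes on $W$, and $\varphi$ is orthogonal to $Y'$. So $Q\leq0$ on the space $Y'\oplus\R\varphi$ of dimension $\nu+1$. This space contains a nonzero function that vanishes on the $\nu$ negative edges. On that function $Q$ is positive, a contradiction.
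\end{proof}

\subsection*{The construction}

\begin{prop}\label{prop:network}
Let $r\geq2$ and $g\geq\frac32r(r+3)$. There is a connected graph of genus $g$, without bridges and with all valences at least three, whose space of flows has a rigid subspace of dimension at least $3r-3$.
\end{prop}
\begin{proof}
Throughout, $i,j\in\{1,\dots,r\}$ and $a\in\Z/3$.

\medskip
(1)\quad\emph{The graph.} The vertices are the ground $o$, the \emph{centers} $z_i$, the \emph{corners} $(i,a)$, and vertices $(i,a,j)$ for $j\neq i$. The edges are the following.
\begin{itemize}
\item For each $(i,a)$ there is a \emph{wire}, a path from $(i,a)$ to $(i,a+1)$ through the vertices $(i,a,j)$ in increasing order of $j$.
\item A \emph{spoke} joins $z_i$ to each corner $(i,a)$.
\item One edge joins $o$ to each center and one to each corner.
\item For $i<j$ and each $a$, a \emph{rung} joins $(i,a,j)$ to $(j,a,i)$.
\end{itemize}
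Without the rungs this is a union of $r$ subdivided copies of the complete graph on five vertices, glued at $o$. So the genus is $6r+3\binom r2=\frac32r(r+3)$. We add loops at $o$ to reach genus $g$. There are no bridges and all valences are at least three.

\medskip
(2)\quad\emph{The conductances.} They depend on a number $\eta>0$ and on a tuple $p$ of real parameters
\[
 \alpha_{iaj},\qquad t_{iaj}=t_{jai},\qquad\kappa_{ia},\qquad\gamma_{ia},\qquad\gamma_i .
\]
We require that the $\alpha_{iaj}$ lie in $(0,1)$ and increase strictly with $j$, and that $t_{iaj}>0$, $\gamma_{ia}>0$ and $\gamma_i<0$. These conditions are open.

On the wire from $(i,a)$ to $(i,a+1)$ we give the two ends the positions $0$ and $1$, and the vertex $(i,a,j)$ the position $\alpha_{iaj}$. A wire edge between positions $\alpha<\alpha'$ gets the conductance $1/(\eta(\alpha'-\alpha))$. The spoke to $(i,a)$ gets $\kappa_{ia}-3/\eta$. The edges from $o$ to $(i,a)$ and to $z_i$ get $\gamma_{ia}$ and $\gamma_i$. The rung at $(i,a,j)$ gets $t_{iaj}$, and the loops get $1$. For bounded $p$ and small $\eta$ no conductance is zero and exactly $4r$ are negative, namely those of the edges at the centers.

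\medskip
(3)\quad\emph{The energy.} For a potential $u$ put
\begin{gather*}
 y_{ia}=u(i,a),\qquad\bar y_i=\tfrac13\sum_ay_{ia},\qquad x_{ia}(\alpha)=(1-\alpha)y_{ia}+\alpha\,y_{i,a+1},\\
 v_i=u(z_i)-\bar y_i,\qquad v_{iaj}=u(i,a,j)-x_{ia}(\alpha_{iaj}).
\end{gather*}
Then $(y,v)$ are linear coordinates on the space of potentials. The energy of a wire is
\[
 \eta^{-1}\bigl((y_{i,a+1}-y_{ia})^2+P_{ia}(v)\bigr),
\]
where $P_{ia}$ is a positive definite form in the $v_{iaj}$, $j\neq i$. Explicitly, $P_{ia}$ is the sum of $(dv)^2/(\alpha'-\alpha)$ over the edges of the wire, with $v=0$ at both ends. The mixed term vanishes because the increments $dv$ sum to zero. The summands $-3/\eta$ on the three spokes at $z_i$ contribute
\[
 -\eta^{-1}\Bigl(3\sum_a(y_{ia}-\bar y_i)^2+9v_i^2\Bigr).
\]
Since $\sum_a(y_{i,a+1}-y_{ia})^2=3\sum_a(y_{ia}-\bar y_i)^2$, the terms in $y$ cancel. We obtain
\[
 \cE=\eta^{-1}D_p(v)+G_p(y,v),\qquad D_p(v)=\sum_{i,a}P_{ia}(v)-9\sum_iv_i^2 .
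\]
The forms $D_p$ and $G_p$ are independent of $\eta$ and smooth in $p$. The form $D_p$ is nondegenerate with exactly $r$ negative eigenvalues.

Let $F(p,\eta)$ be the Schur complement of $\cE$, a quadratic form in $y\in\R^{3r}$. In block matrix notation
\[
 F(p,\eta)=G_{yy}-\eta\,G_{yv}(D+\eta\,G_{vv})^{-1}G_{vy}.
\]
So $F$ is defined and smooth near every point $(p,0)$, and
\begin{equation}\label{eq:limit}
\begin{split}
 F(p,0)={}&\sum_{i<j}\sum_at_{iaj}\bigl(x_{ia}(\alpha_{iaj})-x_{ja}(\alpha_{jai})\bigr)^2\\
 &+\sum_i\Bigl(\sum_a\kappa_{ia}(y_{ia}-\bar y_i)^2+\sum_a\gamma_{ia}y_{ia}^2+\gamma_i\bar y_i^2\Bigr).
\end{split}
\end{equation}

\medskip
(4)\quad\emph{A regular point of small rank.} Group the variables into the $r$ triples $y_i=(y_{ia})_a$. For $i<j$ the part of \eqref{eq:limit} that is bilinear in $y_i$ and $y_j$ equals $-2B_{ij}$, where
\[
 B_{ij}=\sum_at_{iaj}\,x_{ia}(\alpha_{iaj})\,x_{ja}(\alpha_{jai}).
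\]
This is a polynomial function of nine parameters, and the sets of parameters for different pairs $\{i,j\}$ are disjoint. At the point where the three $t$'s are $1$ and the six $\alpha$'s are $0$, its partial derivatives are
\[
 y_{ia}y_{ja},\qquad(y_{i,a+1}-y_{ia})\,y_{ja},\qquad y_{ia}\,(y_{j,a+1}-y_{ja})\qquad(a\in\Z/3).
\]
They form a basis of the bilinear forms in $y_i$ and $y_j$, because every element of $\Z/3$ is $0$, $1$ or $-1$. The partial derivatives remain a basis near this point. We choose $0<\tau_1<\dots<\tau_r<1$ so small that they are a basis, for all $i<j$, at
\[
 t_{iaj}=1,\qquad\alpha_{iaj}=\tau_j .
\]
Put $\xi_{ia}=(1-\tau_i)y_{ia}+\tau_i\,y_{i,a-1}$. For these parameter values we have the identity
\[
 B_{ij}=\sum_ax_{ia}(\tau_j)\,x_{ja}(\tau_i)=\sum_a\xi_{ia}\xi_{ja}.
\]
Indeed, in both sums the coefficient of $y_{ia}y_{ja}$ is $(1-\tau_i)(1-\tau_j)+\tau_i\tau_j$, that of $y_{ia}y_{j,a+1}$ is $\tau_i(1-\tau_j)$, and that of $y_{i,a+1}y_{ja}$ is $(1-\tau_i)\tau_j$. Hence $F(p,0)$ differs from
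\[
 F_0=-\sum_a\Bigl(\sum_i\xi_{ia}\Bigr)^2
\]
by a sum of quadratic forms in the single triples $y_i$.

We remove this difference by means of the second line of \eqref{eq:limit}. Fix $i$ and write $d_a=y_{ia}-\bar y_i$. The three squares $d_a^2$ span the quadratic forms in the $d_a$, and $y_{ia}^2=d_a^2+2d_a\bar y_i+\bar y_i^2$. So the seven forms $d_a^2$, $y_{ia}^2$ and $\bar y_i^2$ span all quadratic forms in $y_i$. They satisfy the relation
\[
 \sum_ay_{ia}^2-\sum_ad_a^2-3\bar y_i^2=0.
\]
By adding a large positive multiple of this relation we can represent any quadratic form in $y_i$ with $\gamma_{ia}>0$ and $\gamma_i<0$.

We have found an admissible $p_0$ with $F(p_0,0)=F_0$. Moreover, $F(\cdot,0)$ is a submersion at $p_0$ to the space of all quadratic forms in $y$. For the parameters $t,\alpha$ give arbitrary variations of the off-diagonal blocks, while $\kappa,\gamma$ give arbitrary variations of the diagonal blocks and do not affect the others.

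\medskip
(5)\quad\emph{Conclusion.} By the implicit function theorem, for small $\eta>0$ there is $p$ close to $p_0$ such that $F(p,\eta)=F_0$ and $F(\cdot,\eta)$ is a submersion at $p$. We check the hypotheses of Lemma~\ref{lem:energy} for the corresponding conductances, with $\nu=4r$.

The form $\cE(0,v)=\eta^{-1}(D_p+\eta G_{vv})$ is nondegenerate with $r$ negative eigenvalues. The form $F_0$ is negative semidefinite on $\R^{3r}$ and has rank at most $3$. Hence $\cE$ is negative semidefinite on a subspace of dimension $4r$, and
\[
 \dim\ker\cE=\dim\ker F_0\geq3r-3 .
\]
Now keep $\eta$ fixed and vary $p$. The derivative of $F$ in any direction is $y\mapsto\dot\cE(Hy)$, where $\dot\cE(u)=\sum_e\dot c_e\,du_e^2$. Since $F(\cdot,\eta)$ is a submersion, every quadratic form on $\ker F_0$ is the restriction of such a derivative. As $H$ identifies $\ker F_0$ with $\ker\cE$, the forms $du_e^2$ span the quadratic forms on $\ker\cE$.
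\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We now assemble the preceding sections to prove Theorem~\ref{thm:main}.

\subsection*{The upper bound}
Let $(X,L)$ be as in (a). By Lemma~\ref{lem:twist} we may assume $\deg L\geq2g+1$. Take a family as in Lemma~\ref{lem:deform} and shrink $T$ so that all fibers are smooth. By Riemann--Roch, $h^0(L_t)$ and $h^0(L_t^2)$ are constant. Lemma~\ref{lem:semicont} then allows us to replace $X$ by a nearby Petri curve with a real point.

Let $k=\py(X,L)$. There is nothing to prove if $k\leq2$. Otherwise $\Sigma_{k-1}\neq\Sigma$, and Proposition~\ref{prop:critical} yields a critical subspace of dimension $k-1$. Proposition~\ref{prop:bundle} gives $\binom{k-1}2\leq3g-3$. This means $(k-\frac32)^2\leq6g-\frac{23}4$, so $k<\sqrt{6g}+\frac32$.

\subsection*{The lower bound}
For $g\leq18$ the bound in (b) is negative, so assume $g\geq19$. We use the following objects:
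\begin{itemize}
\item $r\geq2$ is the largest integer with $\frac32r(r+3)\leq g$;
\item $\Gamma$ is a graph of genus $g$ as in Proposition~\ref{prop:network};
\item $\varphi^1,\dots,\varphi^k$ is a basis of a rigid space of flows on $\Gamma$, with $k\geq3r-3$;
\item $X_0$ is a nodal curve with dual graph $\Gamma$. It consists of one copy of $\PP^1_{\R}$ for each vertex, with a real point marked for each half-edge at that vertex, and the two points belonging to an edge are identified.
\end{itemize}
The marked points on each component are distinct but otherwise arbitrary. By maximality of $r$ we have $6g<9(r+1)(r+4)<(3r+\frac{15}2)^2$. Hence
\[
 k\geq3r-3>\sqrt{6g}-\tfrac{21}2 .
\]

The curve $X_0$ is stable of genus $g$ and totally real. A section of its dualizing sheaf is a differential on each component with at most simple poles at the marked points, such that the residues at the two branches of each node are opposite. Taking residues therefore identifies $H^0(X_0,K)$ with the space of flows on $\Gamma$.

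Let $\omega_i$ correspond to $\varphi^i$ and put $f=\omega_1^2+\dots+\omega_k^2$. Suppose that $f$ is also the sum of the squares of the sections corresponding to flows $\psi^1,\dots,\psi^m$. Comparing the coefficients of the double poles at the node $e$ gives $\sum_i(\psi^i_e)^2=\sum_i(\varphi^i_e)^2$. By Lemma~\ref{lem:rigid} we get $m\geq k$. Thus $\py(X_0,K)\geq k$.

Take a family $\cX\to T$ through $X_0$ as in Lemma~\ref{lem:deform} and equip it with the relative dualizing sheaf. On every stable curve $h^0(K)=g$ and $h^0(K^2)=3g-3$. So Lemma~\ref{lem:semicont} shows that $\py(X_t,K)\geq k$ for all real $t$ near $t_0$. Among these fibers there are smooth curves, even Petri curves, and they have real points.\qed

\begin{rem}
The curves just constructed are not hyperelliptic, by \eqref{eq:petri}, so they are canonically embedded in $\PP^{g-1}$. Lemma~\ref{lem:semicont} shows that the inequality in (b) persists under all small real deformations. It does not hold for all curves of genus $g$, since the bound $\delta+1$ is smaller on curves of small gonality.
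\end{rem}

\section{Coordinate Rings of Affine Curves}\label{sec:affine}

The upper bound for affine curves follows at once from its independence of the line bundle. For the lower bound we need the points at infinity to be real, so that poles cannot cancel in a sum of squares.

\begin{lem}\label{lem:realzeros}
For $g\geq19$ the curve $X$ in Theorem~\ref{thm:main}(b) can be chosen to carry a real regular differential $\omega\neq0$ all of whose zeros are real.
\end{lem}
\begin{proof}
We keep the notation of Section~\ref{sec:proof}. As $\Gamma$ has no bridges, there is a flow that is nonzero on every edge. It prescribes nonzero residues $\rho_1,\dots,\rho_d$ with sum zero at a vertex of valence $d$. We number them so that the positive ones come first, and we place the corresponding marked points at $x_1<\dots<x_d$ on the real line.

On this component the associated section $\omega_0$ of $K$ is $\sum_l\rho_l\,dx/(x-x_l)$. It vanishes between any two consecutive marked points whose residues have the same sign. This gives $d-2$ zeros, and $d-2$ is the degree of $K$ on the component. So $\omega_0$ has $2g-2$ simple zeros in total, all at smooth real points of $X_0$.

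Since the spaces $H^0(X_t,K)$ form a vector bundle, $\omega_0$ extends to a family of sections $\omega_t$. By the implicit function theorem $\omega_t$ has $2g-2$ distinct real zeros for real $t$ near $t_0$. On a smooth fiber these are all of its zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Let $X$ be the smooth projective model of $C$ and $D$ the reduced divisor $X\setminus C$. Any finitely many elements of $\R[C]$ lie in $H^0(X,\cO(nD))$ for some $n$. The sum of their squares is therefore a sum of $\py(X,\cO(nD))$ squares in $\R[C]$. The upper bound follows from Theorem~\ref{thm:main}(a).

For the lower bound we may assume $g\geq19$. Take $X$ and $\omega$ as in Lemma~\ref{lem:realzeros}, and let $C$ be the complement of the zeros of $\omega$. Let $\omega_1^2+\dots+\omega_k^2$ have length $k=\py(X,K)$, and put
\[
 f=(\omega_1/\omega)^2+\dots+(\omega_k/\omega)^2\in\R[C].
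\]
Suppose that $f=h_1^2+\dots+h_m^2$ with $h_i\in\R[C]$. Every point $x\in X\setminus C$ is real, so
\[
 2\min_i\ord_x(h_i)=\ord_x(f)\geq-2\ord_x(\omega).
\]
Hence the $h_i\omega$ are regular differentials on $X$, and the sum of their squares is $\sum\omega_i^2$. This forces $m\geq k>\sqrt{6g}-\frac{21}2$.
\end{proof}

\section{Comparison with Quadratic Persistence}\label{sec:qp}

We close by showing that the lower bound of \cite{BSSV22} cannot detect our examples. Let $X\subseteq\PP^n$ be a smooth real curve with a real point, embedded by a complete linear series $H^0(X,L)$. Its \emph{quadratic persistence} $\qp(X)$ is the least number of general points of $X$ from which one has to project so that the image lies on no quadric. By \cite[Theorem~1.3]{BSSV22},
\[
 \py(X,L)\geq n+1-\qp(X).
\]

\begin{prop}\label{prop:qp}
If $X$ has genus $g$, then $m=n+1-\qp(X)$ satisfies $\binom{m-1}2\leq g$. In particular $m\leq\sqrt{2g}+2$.
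\end{prop}
\begin{proof}
Let $N$ be the twist of $L$ by the negative of the sum of $\qp(X)$ general complex points. Then $h^0(N)=m$, and $\Sym^2H^0(N)\to H^0(N^2)$ is injective. By Riemann--Roch $\deg N\leq m+g-1$. So $N^2$ embeds into a line bundle of degree $2m+2g-2$, which has $2m+g-1$ independent sections. Thus $\binom{m+1}2\leq2m+g-1$, which is the claim.
\end{proof}

Together with Theorem~\ref{thm:main}(b) this gives the following.

\begin{cor}
For every $g\geq19$ there is a smooth real canonical curve $X\subseteq\PP^{g-1}$ with a real point such that
\[
 \py(X,K)-\bigl(g-\qp(X)\bigr)>(\sqrt6-\sqrt2)\sqrt g-\tfrac{25}2 .
\]
\end{cor}

\end{document}
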